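\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rb}{\mathbb R}
\newcommand{\Sb}{\mathbb S^{d-1}}
\newcommand{\Pb}{\mathbb P}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Sc}{\mathcal S}

\title[Nonradial instability of collapsing rings]{Nonradial instability of collapsing-ring blowup for the Keller-Segel system in three dimensions and higher}
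\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In dimension $d\ge3$, the parabolic-elliptic Keller-Segel system has solutions whose mass gathers on a shrinking sphere and forms a Dirac mass. Collot, Ghoul, Masmoudi and Nguyen proved that this ring blowup is radially stable, and conjectured that it is unstable without symmetry. We prove this conjecture for all $d\ge3$. Every ring has arbitrarily small, smooth, compactly supported perturbations which destroy it: either the solution is no longer confined to the region in which the ring collapses, or it collapses strictly faster than a sphere can and does not remain round. The instability is driven by a displacement of the sphere away from its center of mass. We follow this displacement with a convergent expansion, and then show by a monotonicity formula that the solution cannot recover from it.
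\end{abstract}

\maketitle

\section{Introduction}

\subsection{Collapsing rings for the parabolic-elliptic Keller-Segel system}

We study nonnegative solutions of the chemotaxis model \cite{KS}
\begin{equation}\label{ks}
\pa_tu=\Delta u-\dv(u\nabla\Phi_u),\qquad -\Delta\Phi_u=u\qquad\text{in }\Rb^d.
\end{equation}
Data in $L^1\cap L^\infty$ generate a unique maximal solution, which is smooth and positive for later times and conserves mass. The equation is invariant under translations and under the scaling $u\mapsto\mu^2u(\mu x,\mu^2t)$. If the second moment is finite, then
\begin{equation}\label{free}
\frac d{dt}\int\Big(u\log u-\frac12u\Phi_u\Big)=-\int u|\nabla\Phi_u-\nabla\log u|^2 .
\end{equation}
Throughout the paper, integrals over $\Rb^d$ are taken with respect to $dx/|\Sb|$, and integrals over $\Sb$ are averages.

For $d=2$, concentration of a Dirac mass was constructed in \cite{HV,RS}, and it is stable without symmetry \cite{CGMN2}. For $d\ge3$ several mechanisms coexist; see \cite{BCKSV}. There are self-similar solutions, whose stability is studied in \cite{GS,CZ} in the radial class and in \cite{LZ,LSZ} outside of it. There are also type I solutions with a logarithmic correction \cite{NNZ}, concentrating stationary states for $d\ge11$ \cite{HQSW}, and axisymmetric solutions that blow up on circles \cite{HNS,BDPM}.

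The known mechanism that creates a point mass at the blowup time in dimension $d\ge3$ is the collapsing ring. It was found formally in \cite{HMV}, and constructed in \cite{CGMN} for an open set of radial data. Its profile is
\[
W=Q',\qquad Q(\xi)=\frac{e^{\xi/2}}{1+e^{\xi/2}} .
\]
In Remark 1.3 of \cite{CGMN}, the authors state that they suspect it to be unstable under nonradial perturbations. To our knowledge this has remained open, even for the linearized equation.

\begin{definition}[Collapsing ring]\label{def:ring}
A radial solution $U\ge0$ on $[0,T)$, with $U(x,0)\le C\jx^{-d-3}$, is a \emph{collapsing ring} if there are $M,C,c>0$, $\kappa\in(0,1)$ and a positive $R\in C^1([0,T))$ such that, with $\lambda=R^{d-1}/M$ and $\xi=(|x|-R)/\lambda$,
\begin{equation}\label{ring}
\begin{gathered}
R\to0,\qquad R^{d-1}\dot R\to-\tfrac M2,\qquad \|\lambda^2U-W(\xi)\|_{L^\infty}\to0\qquad\text{as }t\to T,\\
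U\le C\lambda^{-2}e^{-c|\xi|}+C(T-t)^{\kappa-1}.
\end{gathered}
\end{equation}
\end{definition}

The solutions of \cite{CGMN} with decaying data are collapsing rings. The limits in \eqref{ring} are Theorem 1.1 and the modulation equations of that paper. The upper bound follows from its bootstrap estimates, together with interior parabolic regularity in the inner zone.

We shall rule out a behavior that is much weaker than \eqref{ring}.

\begin{definition}[Confined collapse]\label{def:conf}
Let $K\ge1$. A solution $u$ on $[t_0,T_*)$, with $T_*\le K$, is a \emph{$K$-confined collapse} if there are $x_*\in\Rb^d$ and $M_*\ge1/K$ such that the balls $\mathcal B_t=B(x_*,K(T_*-t)^{1/d})$ satisfy
\[
u(t)\le K\ \text{ outside }\mathcal B_t\ \text{ for all }t\in[t_0,T_*),\qquad \int_{\mathcal B_t}u(t)\to M_*\ \text{ as }t\to T_* .
\]
We then set $\rho(t)=\big(\frac d2M_*(T_*-t)\big)^{1/d}$. The collapse is \emph{round} if there are a constant $C$ and spheres $\Sigma_t$, with radii in $[\rho/C,C\rho]$, such that for $t$ close to $T_*$
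\begin{equation}\label{round}
C^{-1}\rho^{2-2d}\,\mathbf 1_{\{D\le1/C\}}\le u\le C\rho^{2-2d}e^{-D/C}+C,\qquad D=\rho^{1-d}\operatorname{dist}(x,\Sigma_t).
\end{equation}
\end{definition}

In a confined collapse, nothing is assumed about $u$ inside $\mathcal B_t$ apart from its limiting mass. By Lemma \ref{lem:radial}, a collapsing ring is a round $K$-confined collapse for some $K$. It satisfies $\int_{\mathcal B_t}|x-x_*|^2u\sim M_*\rho^2$, because its mass lies near the sphere of radius $\rho$. The constant $K$ comes from the estimates \eqref{ring}, which in \cite{CGMN} are uniform for nearby radial data.

\begin{theorem}[Nonradial instability of collapsing rings]\label{thm}
Let $d\ge3$, let $U$ be a collapsing ring, and let $t_0\in(0,T)$. There is $\varphi\in C_c^\infty(\Rb^d)$, of the form $\varphi_1(|x|)x_1$, with the following property. For every $K\ge1$ there is $\ep_K>0$ such that, for $0<|\ep|\le\ep_K$, the solution $u_\ep$ of \eqref{ks} with
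\[
u_\ep(t_0)=U(t_0)+\ep\varphi>0
\]
satisfies one of two alternatives.
\begin{enumerate}
\item[(a)] It is not a $K$-confined collapse.
\item[(b)] It is a $K$-confined collapse which is not round, and
\begin{equation}\label{fast}
\limsup_{t\to T_*}\ \frac1{M_*\rho^2}\int_{\mathcal B_t}|x-x_*|^2u_\ep>1 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
In case (a) the ring may, for instance, break up and blow up before it reaches a point. In case (b), the inequality \eqref{fast} says that the mass is too spread out for a sphere with the same remaining lifetime. In particular, the rescaled solution does not converge to the ring even in the sense of measures. Nor does it stay near the family of all rings, since \eqref{round} fails for every $C$. The time, point and mass of the collapse are all allowed to change with $\ep$.
\end{remark}

\begin{remark}
We do not identify the singularity that $u_\ep$ actually forms. Moreover, $K$ is fixed before $\ep$, as is usual for Lyapunov stability. So we do not exclude that, after an excursion whose size is unbounded as $\ep\to0$, some part of the solution forms a new ring.
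\end{remark}

\noindent\textbf{Comments}: \emph{(i) From linear to nonlinear instability.} On the spherical harmonics of degree $\ell$, the linearized flow formally reduces to the $2\times2$ matrix $A_\ell$ of \eqref{Al}. Its top eigenvalue behaves like $\ell/2$, as for the Kelvin-Helmholtz instability. Viscosity stops this growth only when $\ell\sim R/\lambda$, and $R/\lambda\to\infty$. There is thus no fastest mode, and the usual perturbation argument does not apply. We sum the whole expansion in $\ep$ instead. This is in the spirit of the analytic theory of vortex sheets \cite{SSBF} and of the works \cite{G,GN} on boundary layers.

\emph{(ii) Link with aggregation sheets.} Without viscosity, the ring is a spherical sheet solving the Newtonian aggregation equation. Matrices such as $A_\ell$ were used for stationary sheets in \cite{vB}. Our monotonicity formula is a self-similar energy of the type introduced by Giga and Kohn \cite{GK}. The use of such a quantity to make an instability irreversible is familiar from mean curvature flow \cite{CM}. The moment of order $d$, which also plays a role below, is classical in blowup proofs for \eqref{ks}; see \cite{B}.

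\subsection{Ideas of the proof}

Let $M=1$ and $\nu=R^{d-2}$, so that $\nu$ is the relative thickness of the ring.

\smallskip\noindent\textbf{The unstable mode:} If one side of the sphere is heavier, it falls faster, and the geometric center moves away from it. The center of mass is conserved, so the imbalance $\mu$ must increase. We show that $\mu=R^{-(d-1)+o(1)}$ for a suitable solution of the linearized equation.

\smallskip\noindent\textbf{Nonlinear growth:} We work in the frame of the moving center and write the higher order terms as $-\dv f_n$. In the equation for $f_n$, the two terms of size $\lambda^{-2}$ cancel exactly. What remains is a Fokker-Planck operator, plus terms of size $n/(T-t)$. The expansion then converges as long as $|\ep|\mu\ll\nu^{7/8}$.

\smallskip\noindent\textbf{No recovery:} At that stage we give up all pointwise control. For a confined collapse that violates \eqref{fast}, three Pohozaev identities and the free energy show that a third moment of the solution is bounded by quantities that are \emph{quadratic} in the distance to the sphere. In our situation this gives $|\ep|\mu\lesssim\nu|\log\nu|$, which is incompatible with $|\ep|\mu\approx\nu^{7/8}$.

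\section{Formulation of the problem}

By scaling we take $M=1$. We write $x=r\omega$ and
\[
\lambda=R^{d-1},\quad \nu=R^{d-2},\quad \zeta=\frac rR,\quad \Phi=\Phi_U,\quad m=\int_0^rUs^{d-1}ds,
\]
so that $\nabla\Phi=-mr^{1-d}\omega$. The notation $o(1)$ refers to $t\to T$, and \emph{late} means close to $T$. On compact subintervals of $[t_0,T)$, the function $U$ and its derivatives are $O(\jx^{-d-3})$. Hence bounds with unspecified constants need only be proved at late times. We fix a smooth cut-off $\chi=\chi(\zeta)\in[0,1]$, equal to $1$ on $[\frac12,2]$ and supported in $[\frac14,4]$.

\subsection{The radial ring}

Set
\[
\Tc=\pa_t-\Delta+\nabla\Phi\cdot\nabla,\qquad \Gamma_c=\exp\big(-c|r^2-R^2|R^{-d}\big),\qquad \Wc_0=(r^2+R^2)^{\frac{1-d}2}\jx^{-2}.
\]

\begin{lemma}\label{lem:radial}
There are $c_0\in(0,\frac1{16}]$ and $\xi_0>0$ such that, for $c\in\{c_0/2,c_0\}$, $|\xi|\ge\xi_0$ and late times,
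\begin{equation}\label{barrier}
\Tc\Gamma_c\ge\tfrac c4\lambda^{-2}\Gamma_c-R^{4d}\jx^{-d-3}.
\end{equation}
Moreover, on $[t_0,T)$,
\begin{equation}\label{Ubd}
U\le C\lambda^{-2}\Gamma_{c_0}+C\jx^{-d-3},\qquad |U_r|\le C\lambda^{-3}\Gamma_{c_0}+C\Wc_0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{ring}, $m(R+\lambda\xi,t)\to Q(\xi)$. So we can choose $\xi_0$ such that, at late times, $m\ge\frac78$ for $\xi\ge\xi_0$ and $m\le\frac18$ for $\xi\le-\xi_0$. For $\zeta$ near $1$ we compute
\[
\lambda^2\,\frac{\Tc\Gamma_c}{\Gamma_c}=c\operatorname{sign}(\xi)\Big(2m\zeta^{2-d}-1-\tfrac d2(\zeta^2-1)\Big)-4c^2\zeta^2+o(1).
\]
This is at least $c/4$ if $|\xi|\ge\xi_0$ and $|\zeta-1|\le\zeta_0(d)$. For $|\zeta-1|\ge\zeta_0$ we have $\Gamma_c\le\exp(-c'(1+\zeta^2)/\nu)$, and the last term of \eqref{barrier} absorbs everything.

Next, $\Tc U=U^2$. Take $3c_0$ smaller than the constant $c$ of \eqref{ring}, and let
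\[
\bar U=A\exp\Big(A'\int_0^t(T-s)^{\kappa-1}ds\Big)\big(\lambda^{-2}\Gamma_{c_0}+\jx^{-d-3}\big).
\]
The drift points inward, so $\Tc\jx^{-d-3}\ge-C\jx^{-d-3}$. Hence \eqref{barrier} and the upper bound in \eqref{ring} give $\Tc\bar U\ge U\bar U$ for $|\xi|\ge\xi_1$ and late times, once $\xi_1$ and $A'$ are large. For $A$ large we have $U\le\bar U$ on $\{|\xi|\le\xi_1\}$ and at a fixed late time. The comparison principle gives the first bound in \eqref{Ubd}.

The second bound is the interior gradient estimate for $\Tc U=U\cdot U$, on backward cylinders whose radius is a small multiple of $\min(r+R,1)^{d-1}$. At that scale the coefficients are bounded.
\end{proof}

We record some consequences. Writing $M_R=\int U\chi$, we have
\begin{equation}\label{cons}
\begin{gathered}
M_R\to1,\qquad \int|r-R|\,U\chi\le C\lambda,\qquad U(1-\chi)\le C\jx^{-d-3},\qquad |\nabla\Phi|\le C(r+R)^{1-d},\\
\frac m{r^d}\le\frac{1+o(1)}{R^d},\qquad \frac m{r^d}\le\frac{\frac18+o(1)}{R^d}\ \text{ for }\zeta\ge2,\qquad \frac m{r^d}\le C\ \text{ for }\zeta\le\tfrac12 .
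\end{gathered}
\end{equation}
By parabolic regularity, we also have $\lambda^3U_r\to W'(\xi)$ locally uniformly in $\xi$.

\subsection{Linearized problems}

Given a function $p(t)$ with $p(t_0)=0$, we look for an expansion
\begin{equation}\label{series}
u_\ep\big(x+\ep p(t)e_1,t\big)=U+\sum_{n\ge1}\ep^nw_n,\qquad E_n=\nabla\Phi_{w_n}.
\end{equation}
Let $\mathcal Lw=\Delta w-\dv(w\nabla\Phi+U\nabla\Phi_w)$. The first term solves
\begin{equation}\label{w1}
\pa_tw_1=\mathcal Lw_1+\dot p\,\pa_1U,\qquad w_1(t_0)=\varphi .
\end{equation}
For $n\ge2$ we need $\pa_tw_n=\mathcal Lw_n-\dv G_n$ and $w_n(t_0)=0$, where
\[
G_n=\sum_{j=1}^{n-1}w_jE_{n-j}-\dot p\,w_{n-1}e_1 .
\]
We write $w_n=-\dv f_n$. Then $E_n=\Pb f_n$, where $\Pb=\nabla\Delta^{-1}\dv$. Let $\Fc f=\Delta f-\pa_j(\pa_j\Phi\,f)$ be the Fokker-Planck operator, acting on each component. Taking the divergence shows that it suffices to solve
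\begin{equation}\label{flux}
\pa_tf_n=\mathcal Af_n+G_n,\quad f_n(t_0)=0,\qquad \mathcal Af=\Fc f+\nabla^2\Phi\,f+U\Pb f .
\end{equation}
Since $\nabla^2\Phi=B-U\omega\otimes\omega$, we have
\begin{equation}\label{A}
\mathcal A=\Fc+B+U\Kc,\qquad B=\frac m{r^d}(d\,\omega\otimes\omega-I),\qquad \Kc=\Pb-\omega\otimes\omega .
\end{equation}
For $n\ge3$ the source is itself a divergence. With $(\dv S)_i=\pa_jS_{ij}$,
\begin{equation}\label{Sn}
G_n=\dv S_n,\qquad S_n=\dot p\,e_1\otimes f_{n-1}-\sum_{j=1}^{n-1}\Big(E_j\otimes E_{n-j}-\tfrac12(E_j\cdot E_{n-j})I\Big).
\end{equation}

For a tensor field $F$, let $|F|_\omega(r)$ be the norm in $L^2(\Sb)$ of $(1+\mathcal C)^dF(r\,\cdot)$, where $\mathcal C\ge0$ is the Casimir operator of the action of rotations. This is equivalent to the $H^{2d}(\Sb)$ norm of the components, so it controls products and the supremum. The operator $\mathcal C$ commutes with $\dv$, $\Pb$, $\Fc$ and $B$. We set
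\[
\|F\|_p=\big\||F|_\omega\big\|_{L^p(r^{d-1}dr)} .
\]
The properties of these norms are listed in Appendix \ref{app}.

\subsection{The linearized operator on spherical harmonics}

The vector fields in \eqref{flux} are invariant under the orthogonal maps that fix $e_1$. Such a field is a sum of components
\[
f^1(r)Y_\ell\,\omega+f^2(r)\Lambda^{-1/2}\nabla_\omega Y_\ell,\qquad k=\ell+d-2,\quad \Lambda=\ell k,\quad N=\ell+k .
\]
Here $Y_\ell$ is the normalized zonal harmonic, and $f^2$ is absent if $\ell=0$. We identify a component with the pair $(f^1,f^2)$. A field has \emph{degree at most $n$} if only $\ell\le n$ occur. Degrees add under products, and $\mathcal A$ preserves each $\ell$. As $w_1$ has degree $1$, the fields $f_n$ and $G_n$ have degree at most $n$.

\begin{lemma}\label{lem:K}
We have $\Kc=0$ for $\ell=0$. For $\ell\ge1$, set $e_+=(\ell,\sqrt\Lambda)$ and $e_-=(-k,\sqrt\Lambda)$. Then
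\begin{equation}\label{Kker}
\Kc f(r)=\frac{e_-\otimes e_+}{N}\int_0^r\frac{s^{\ell-1}}{r^{k+1}}f\,s^{d-1}ds+\frac{e_+\otimes e_-}{N}\int_r^\infty\frac{r^{\ell-1}}{s^{k+1}}f\,s^{d-1}ds .
\end{equation}
In particular, if $f$ has degree at most $n$, then
\begin{equation}\label{Kbd}
|\Kc f|_\omega(r)\le\sqrt{n(n+d-2)}\;r^{-d}\,\|f\|_1 .
\end{equation}
\end{lemma}

\begin{proof}
On the mode $\ell$, the Newton kernel is $N^{-1}\min(r,s)^\ell\max(r,s)^{-k}$. The gradients of $r^\ell Y_\ell$ and $r^{-k}Y_\ell$ are $r^{\ell-1}e_+$ and $r^{-k-1}e_-$. This gives the two integrals in $\Pb f$. Differentiating their endpoints adds the radial vector of length $N^{-1}(e_+-e_-)\cdot f=f^1$, which is removed in $\Kc$.

Finally, $|e_+||e_-|=N\sqrt\Lambda$ and both kernels are at most $r^{-d}$. Orthogonality and Minkowski's inequality give \eqref{Kbd}.
\end{proof}

Averaging $R^d(B+U\Kc)$ across the ring will lead to the symmetric matrices
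\begin{equation}\label{Al}
A_\ell=\frac12\begin{pmatrix}d-1&0\\0&-1\end{pmatrix}+\frac{e_-\otimes e_++e_+\otimes e_-}{2N}
=\begin{pmatrix}\frac{d-1}2-\frac\Lambda N&-\frac{(d-2)\sqrt\Lambda}{2N}\\[2pt]-\frac{(d-2)\sqrt\Lambda}{2N}&\frac\Lambda N-\frac12\end{pmatrix},
\end{equation}
and to $A_0=\frac{d-1}2$. Since $\sqrt\Lambda\le N/2$,
\begin{equation}\label{Albd}
A_\ell\le\max\Big(\frac{3d-4}4,\ \frac{\ell+d-3}2\Big).
\end{equation}

\subsection{The two regimes}

The first regime is perturbative. Let
\[
\Wc=\lambda^{-2}\Gamma_{c_0/2}+R^{1/2}\Wc_0 .
\]

\begin{proposition}[Growth of the perturbation]\label{prop:growth}
There are $\varphi$ as in Theorem \ref{thm}, a locally Lipschitz function $p$ with $p(t_0)=0$, and a positive $\mu\in C^1([t_0,T))$ with the following properties.

\emph{(i)} The solution $w_1=w(r,t)\omega_1$ of \eqref{w1} satisfies
\begin{equation}\label{mode}
|w|\le C\mu\Wc,\qquad |E_1|\le C\mu(r+R)^{1-d},\qquad |\dot p|\le\frac{C\mu}\lambda,\qquad R^d\,\frac{\dot\mu}\mu\to\frac{d-1}2 ,
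\end{equation}
and at late times $\mu=R^{-1}\int_0^\infty\chi w\,r^ddr$.

\emph{(ii)} There is $\delta>0$ such that, for small $\ep\ne0$, the solution $u_\ep$ exists beyond the first time $t_\ep$ at which $|\ep|\mu=\delta\nu^{7/8}$. We have $t_\ep\to T$ as $\ep\to0$. At time $t_\ep$, with $a=\ep\mu$ and $x_\ep=\ep pe_1$,
\begin{equation}\label{state}
u_\ep(x_\ep+\cdot)=U+\ep w_1-\dv f,\qquad f\in L^2,\qquad \|f\|_{L^1}\le CRa^2,\qquad \|u_\ep\|_{L^\infty}\le R^{-C}.
\end{equation}
\end{proposition}

The second regime concerns an arbitrary $K$-confined collapse $u$ with $u(t_0)\le C\jx^{-d-3}$. We use the self-similar variables
\[
y=\frac{x-x_*}\rho,\qquad \frac{d\tau}{dt}=\frac{M_*}{\rho^d},\qquad v=\frac{\rho^d}{M_*}u,\qquad \bar\nu=\frac{\rho^{d-2}}{M_*} .
\]
Primes denote $\tau$-derivatives. Then $\bar\nu'=-\frac{d-2}2\bar\nu$, and
\[
v'+\dv(v\,\mathbf b)=0,\qquad \mathbf b=\nabla\Phi_v-\bar\nu\nabla\log v+\frac y2 .
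\]
The ball $\mathcal B_t$ becomes a fixed ball $\{|y|\le K'\}$. Let $\bar v=\bar\chi v$, where $\bar\chi\in[0,1]$ is a radial cut-off in $C_c^\infty$ equal to $1$ for $|y|\le2K'+1$. Define
\begin{gather*}
\mathfrak m=\int\bar v,\quad \mathbf c=\int y\bar v,\quad I=\int|y|^2\bar v,\quad \Vc=\int(|y|^2-1)^2\bar v,\quad \beta=\int y_1(|y|^2-1)\bar v,\\
P=\int v\Phi_v,\qquad \Sc=\frac1{M_*}\int u\log u\,dx,\qquad \Hc=\bar\nu\Sc-\frac P2-\frac I4,\qquad \Hc_0=-\frac1{2(d-2)}-\frac14 .
\end{gather*}
The number $\Hc_0$ is the value of $-P/2-I/4$ for the uniform measure on the unit sphere. The inequality \eqref{fast} reads $\limsup I>1$.

\begin{proposition}[Rigidity of spherical collapse]\label{prop:rigid}
Let $u$ be a $K$-confined collapse as above.

\emph{(i)} If $\limsup_{\tau\to\infty}I\le1$, then at all times
\begin{equation}\label{rigid}
|\mathfrak m-1|+|\mathbf c|\le C\bar\nu,\qquad \Hc\ge\Hc_0-C\bar\nu,\qquad |\beta|\le C\big((\Hc-\Hc_0)_++\Vc+\bar\nu\big).
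\end{equation}
Here $C$ depends only on $d$, $K$ and bounds for the mass and second moment of $u(t_0)$.

\emph{(ii)} If the collapse is round, then $I\to1$.
\end{proposition}

These propositions are proved in Sections \ref{sec:growth} and \ref{sec:rigid}. They are combined in Section \ref{sec:end}.

\section{Control of the solution in the perturbative regime}\label{sec:growth}

\subsection{The unstable mode}

\begin{proof}[Proof of Proposition \ref{prop:growth} (i)]
For $w_1=w\omega_1$ we have $\Phi_{w_1}=\phi\,\omega_1$, and \eqref{w1} reads
\begin{equation}\label{weq}
\Tc w_1=\big(2Uw+U_r(\dot p-\phi_r)\big)\omega_1,\qquad \phi=\frac1d\Big(r^{1-d}\int_0^rws^dds+r\int_r^\infty w\,ds\Big).
\end{equation}

\textbf{Step 1}. \emph{Modulation.} Fix an odd $\vartheta\in C_c^\infty(\Rb)$ with $\int W'\vartheta\ne0$. Let $t_1$ be a late time, and let $w^\star=\lambda^{-2}\chi\,(2W+\xi W')$ at $t=t_1$. Denote by $w^0\omega_1$ the solution of \eqref{w1} with $p=0$. By Lemma \ref{lem:dense}, we can choose $\varphi$ so that $\sup\jx^{d+1}|w^0(t_1)-w^\star|$ is as small as we like.

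Since $\pa_1U$ solves the linearized equation, $w=w^0+pU_r$ for any $p$ with $p(t_0)=0$. For $t\ge t_1$ we define $p$ and $\mu$ by
\begin{equation}\label{orth}
\int_0^\infty w\,\vartheta(\xi)\,dr=0,\qquad \mu=R^{-1}\int_0^\infty\chi w\,r^ddr .
\end{equation}
This is possible because $\lambda^2\int U_r\vartheta\,dr\to\int W'\vartheta$. We extend $p$ and $\mu$ to $[t_0,t_1]$ in any way compatible with the statement.

The function $2W+\xi W'$ is even, so $p(t_1)$ is as small as we like. We can therefore arrange that $|w-w^\star|\le R\Wc$ at $t=t_1$. Since $\int(2W+\xi W')=1$, this gives $\mu(t_1)\to1$ as $t_1\to T$. Fix $C_0$, independent of $t_1$, such that $|w(t_1)|\le C_0\mu\Wc$ and $|2W+\xi W'|\le\frac12C_0e^{-c_0|\xi|}$.

We now assume that, on some interval $[t_1,t_2]$,
\begin{equation}\label{boot}
\mu>0,\qquad |w|\le2C_0\mu\Wc .
\end{equation}
The formula for $\phi$ gives $|E_1|\le C\mu(r+R)^{1-d}$. The contribution of $R^{1/2}\Wc_0$ to this bound carries an extra factor $R^{1/2}$. Differentiating the first relation in \eqref{orth}, and moving the derivatives of $w$ onto the test function, gives $|\dot p|\le C\mu/\lambda$.

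Next we test \eqref{w1} against $\chi x_1$, and use the identity $\int(w_1\nabla\Phi+UE_1)=0$. Apart from $-\dot pM_R$, only integrals over $\{\chi\ne1\}$ remain. By \eqref{cons} and \eqref{boot} they are $O(\mu R^{3/2}/\lambda+\mu)$. Hence
\begin{equation}\label{com}
\frac1d\,\frac d{dt}(R\mu)=-\dot p+o(1)\frac\mu\lambda .
\end{equation}
In particular $|\dot\mu|\le CR^{-d}\mu$, so that $\mu$ stays positive.

\textbf{Step 2}. \emph{The inner profile.} We claim that, under \eqref{boot} and as $t_1\to T$,
\begin{equation}\label{inner}
\frac{\lambda^2w}\mu\to2W+\xi W',\qquad \frac{\lambda\dot p}\mu\to-\frac{d-2}{2d},
\end{equation}
uniformly for $t\in[t_1,t_2]$ and bounded $\xi$.

Take sequences $t_1^j\to T$ and $t^j\in[t_1^j,t_2^j]$. Consider $\lambda^2w/\mu$ as a function of $\xi$ and of the time $s$ defined by $ds=dt/\lambda^2$, with $s=0$ at $t^j$. By parabolic estimates, a subsequence converges locally uniformly to some $\hat w$ with $|\hat w|\le Ce^{-c_0|\xi|}$ and $\int\hat w\,d\xi=1$. The limit is defined either for all $s\le0$, or on an interval $[s_0,0]$ with $\hat w(s_0)=2W+\xi W'$. The formula for $\dot p$ obtained in Step 1 shows that $\lambda\dot p/\mu$ converges to a continuous function $\pi(s)$.

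Let $h=\int_{-\infty}^\xi\hat w$. By dominated convergence, $\lambda\phi_r/\mu\to\frac1d-h$. Since $\lambda\dot R\to-\frac12$, the equation \eqref{weq} becomes, after one integration in $\xi$,
\[
h_s=h_{\xi\xi}+\big((Q-\tfrac12)h\big)_\xi+\big(\pi-\tfrac1d\big)W .
\]
We have $W'+(Q-\frac12)W=0$. Also, $h_0=Q+\xi W$ satisfies $h_0''+((Q-\frac12)h_0)'=\frac12W$. Put
\[
\alpha(s)=\int(h-h_0)\,d\xi,\qquad \Psi=\int_{-\infty}^\xi(h-h_0-\alpha W).
\]
Then
\[
\alpha_s=\pi+\frac{d-2}{2d},\qquad \Psi_s=\Psi_{\xi\xi}+(Q-\tfrac12)\Psi_\xi,\qquad |\Psi|\le Ce^{-c_0|\xi|}.
\]
Because $Q-\frac12=\frac12\tanh(\xi/4)$ and $4c_0\le1$, the function $e^{-c_0s/4}\cosh^{-4c_0}(\xi/4)$ is a supersolution. Comparing from the time $s_0$, or from times tending to $-\infty$, we get $\Psi=0$.

Thus $\hat w=h_0'+\alpha W'$ with $h_0'$ even, and \eqref{orth} forces $\alpha=0$. This proves \eqref{inner}. Inserting it in \eqref{com} gives
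\begin{equation}\label{rate}
R^d\,\frac{\dot\mu}\mu\to\frac{d-1}2\ge1 .
\end{equation}

\textbf{Step 3}. \emph{The outer zone.} By \eqref{rate}, the factor $\mu\lambda^{-2}$ is increasing, and $\mu R^{1/2}$ grows at a rate at least $\frac12R^{-d}$. The weight $\Wc_0$ is increasing in $t$ and decreasing in $r$, and $|\Delta\Wc_0|\le CR^{-2}\Wc_0$. With \eqref{barrier} we obtain, for $|\xi|\ge\xi_0$,
\[
\Tc(\mu\Wc)\ge\mu\Big(\frac{c_0}8\lambda^{-4}\Gamma_{c_0/2}+\frac14R^{\frac12-d}\Wc_0\Big).
\]
On the other hand, \eqref{weq}, \eqref{Ubd} and Step 1 give
\[
|\Tc w_1|\le C\mu\big(\lambda^{-4}\Gamma_{c_0}+R^{1-d}\Wc_0+\Wc\big).
\]
Hence $|\Tc w_1|\le C_0\Tc(\mu\Wc)$ for $|\xi|\ge\xi_1$, if $\xi_1$ is large and $t_1$ is late. For $|\xi|\le\xi_1$, \eqref{inner} gives $|w|\le C_0\mu\Wc$ if $t_1$ is late enough. By comparison, this bound holds everywhere.

We have improved \eqref{boot}, so it holds on all of $[t_1,T)$. For this fixed solution, Step 2 applies to any sequence $t^j\to T$. It gives \eqref{rate} as $t\to T$.
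\end{proof}

\subsection{Linear estimates}

Let $L$ be a large constant, to be chosen, and set
\[
q=2d,\qquad \lambda_q=\lambda^{2-1/d},\qquad z=\mu\nu^{-7/8},\qquad \Theta_n=R\mu^2z^{n-2}e^{nLt},\qquad \sigma=(R^{-d}+L)^{-1}.
\]
By \eqref{mode}, $R^d\frac d{dt}\log(R\mu^2)\to d-\frac32$, and $R^d\dot z/z$ tends to a limit larger than $\frac54$. So for $L$ large, on all of $[t_0,T)$,
\begin{equation}\label{Theta}
\frac{\dot\Theta_n}{\Theta_n}\ge\gamma_nR^{-d}+\frac{nL}2,\qquad \gamma_n=d-\frac85+\frac54(n-2).
\end{equation}
Given $n$, we write $[F]_p=\sup_t\|F(t)\|_p/\Theta_n(t)$. Until $L$ is fixed, constants do not depend on $L$, and $o_L(1)$ denotes a quantity that tends to $0$ as $L\to\infty$. For example, $\sup_t(\sigma^{1/2}R^{-1}+\sigma\lambda^{-1/2})=o_L(1)$.

\begin{lemma}\label{lem:lin}
There are $L$ and $C$ such that the following holds for all $n\ge2$. If $f$ has degree at most $n$ and solves $\pa_tf=\mathcal Af+G+\dv S$ with $f(t_0)=0$, then
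\[
[f]_1+[\lambda_qf]_q\le C\,\mathfrak F,\qquad \mathfrak F=[R^dG]_1+[R^{d/2}S]_1+[\lambda_qR^dG]_q+[\lambda_qR^{d/4}S]_d .
\]
\end{lemma}

\begin{proof}
We argue on a compact time interval, where all the norms are finite. In Steps 1 to 3 we replace $\mathcal A$ by $\Fc+B+U\chi\Kc$, and prove
\begin{equation}\label{L1}
[f]_1\le C\big([\sigma G]_1+[\sigma^{1/2}S]_1\big).
\end{equation}
Let $g$ solve $\pa_tg=\Fc g+\dv S$ with $g(t_0)=0$. By Lemma \ref{lem:smooth} and \eqref{conv},
\begin{equation}\label{g}
[g]_1\le C[\sigma^{1/2}S]_1 .
\end{equation}
We also use Kato's inequality: if $\pa_tf=\Fc f+H$, then $\pa_t|f|_\omega\le\Fc|f|_\omega+|H|_\omega$.

\textbf{Step 1}. \emph{Large $n$.} By \eqref{cons} and \eqref{Kbd}, the norm of $B+U\chi\Kc$ for $\|\cdot\|_1$ is at most
\[
\Big(d-1+\sqrt{n(n+d-2)}\Big)(1+o(1))R^{-d},
\]
where $o(1)$ does not depend on $n$. For $n\ge n_0(d)$, this is at most $\frac98nR^{-d}+Cn$. Therefore
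\[
\frac d{dt}\|f-g\|_1\le\big(\tfrac98nR^{-d}+Cn\big)\big(\|f-g\|_1+\|g\|_1\big)+\|G\|_1 .
\]
By \eqref{Theta}, $\dot\Theta_n/\Theta_n$ exceeds this growth rate by at least $n/(10\sigma)$, if $n_0$ and $L$ are large. Gronwall's lemma and \eqref{g} give \eqref{L1}, uniformly in $n\ge n_0$.

\textbf{Step 2}. \emph{The local operator.} We now prove \eqref{L1} for $\Fc+B$ in place of $\mathcal A$. Let $\varpi(\zeta)>0$ be such that $\alpha=\zeta\varpi'/\varpi$ is smooth, takes values in $[0,d-1]$, equals $d-1$ on $[\frac12,2]$, and vanishes outside $[\frac14,4]$. Then $\varpi$ is bounded above and below, and by \eqref{cons}
\[
\frac{(\pa_t+\Delta+\nabla\Phi\cdot\nabla)\varpi}\varpi+(d-1)\frac m{r^d}=\frac{\alpha+o(1)}{2R^d}+(d-1-\alpha)\frac m{r^d}\le\frac{\frac{d-1}2+o(1)}{R^d}.
\]
We apply Gronwall's lemma to $\int\varpi|f-g|_\omega\,r^{d-1}dr$. Since $\frac{d-1}2<\gamma_n$ and $\sigma|B|\le C$, this gives the claim.

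\textbf{Step 3}. \emph{Small $n$.} Let $n<n_0$. For a field $h$, let
\[
\langle h\rangle=M_R^{-1}\int_0^\infty U\chi\,h(r\omega)\,r^{d-1}dr .
\]
Define a field $X(\omega,t)$ of degree at most $n$, and a remainder $\tilde f$, by
\[
\dot X=\langle h\rangle,\quad X(t_0)=0,\qquad h=BX+\Kc f,\qquad \tilde f=f-U\chi X .
\]
The measure $U\chi\,r^{d-1}dr$ concentrates at $r=R$, and it has mass $1+o(1)$. Hence $\langle m\rangle\to\frac12$, and each of the sets $\{s<r\}$, $\{s>r\}$ carries half of the product measure. With \eqref{Kker} this gives
\[
\dot X=R^{-d}\Big(\bigoplus_{\ell\le n}A_\ell+o(1)\Big)X+O\big(R^{-d}\|\tilde f\|_1\big).
\]
By \eqref{Albd}, $A_\ell<\gamma_n$ for $\ell\le n$. So $\sup_t|X|_\omega/\Theta_n\le C[\tilde f]_1$.

Since $\pa_tU=\Fc U$ and $\pa_rX=0$, the remainder solves
\[
\pa_t\tilde f=(\Fc+B)\tilde f+U\chi(h-\langle h\rangle)+\mathcal E+G+\dv S .
\]
Here $\mathcal E$ consists of $U\chi\Delta X$ and of terms containing derivatives of $\chi$. By \eqref{Ubd}, $\|\mathcal E\|_1\le CR^{-2}|X|_\omega$. Moreover,
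\[
U\chi(h-\langle h\rangle)=\dv\tilde S,\qquad \tilde S=\Big(r^{1-d}\int_0^rU\chi(h-\langle h\rangle)s^{d-1}ds\Big)\otimes\omega .
\]
The integral over $(0,\infty)$ vanishes, so for $r>R$ we may integrate from infinity instead. On the support of $\chi$ we have $|h|_\omega\le CR^{-d}(|X|_\omega+\|\tilde f\|_1)$. Hence, by \eqref{cons},
\[
\|\tilde S\|_1\le C\int|r-R|\,U\chi\,|h-\langle h\rangle|_\omega\le CR^{-1}\big(|X|_\omega+\|\tilde f\|_1\big).
\]
Step 2 now gives $[\tilde f]_1\le C([\sigma G]_1+[\sigma^{1/2}S]_1)+o_L(1)[\tilde f]_1$. This proves \eqref{L1}.

\textbf{Step 4}. \emph{The full operator.} Let $N_1=[f]_1$ and $N_q=[\lambda_qf]_q$. By interpolation,
\begin{equation}\label{interp}
\|f\|_p\le\lambda^{-2(1-1/p)}\,\Theta_n\,(N_1+N_q)\qquad\text{for }1\le p\le q .
\end{equation}
By \eqref{cons} and the boundedness of $\Pb$, we have $\|U(1-\chi)\Kc f\|_1\le C\|f\|_{4/3}$. Treating this term as a source in \eqref{L1}, we obtain
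\begin{equation}\label{N1}
N_1\le C\mathfrak F+o_L(1)(N_1+N_q).
\end{equation}

To bound $N_q$ in the region $\zeta\ge\frac14$, we use Duhamel's formula for the heat equation from the time $\max(t_0,t-\theta_0\lambda^2)$, where $\theta_0$ is small. The term coming from that time is estimated by \eqref{heat}. In \eqref{flux} we have $|\nabla\Phi|\le C/\lambda$ and $|\nabla^2\Phi|+U\le C\lambda^{-2}$. The function $\Theta_n/\lambda_q$ is increasing, and $\lambda^2\le CR^d$. Thus
\begin{equation}\label{Nout}
[\lambda_q\mathbf 1_{\{\zeta\ge1/4\}}f]_q\le C\theta_0^{-1/2}N_1+C\theta_0^{1/2}N_q+C\mathfrak F .
\end{equation}

For the remaining region, take a cut-off $\chi_0(\zeta)$ equal to $1$ for $\zeta\le\frac14$ and to $0$ for $\zeta\ge\frac12$. On its support, $U$, $\nabla\Phi$ and $\nabla^2\Phi$ are bounded. So $(\pa_t-\Delta)(\chi_0f)$ has the form
\[
\dv\big(O(R^{-1})f+\chi_0S\big)+O(R^{-2})(f,\Pb f)+O(R^{-d})\mathbf 1_{\{\zeta\ge1/4\}}f+O(R^{-1})S+\chi_0G .
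\]
We apply Duhamel's formula from $t_0$, the $L^d\to L^{2d}$ heat estimate for the terms containing $S$, and \eqref{conv} with $\Theta=\Theta_n/\lambda_q$. This yields
\[
[\lambda_q\chi_0f]_q\le o_L(1)N_q+C[\lambda_q\mathbf 1_{\{\zeta\ge1/4\}}f]_q+C\mathfrak F .
\]
We combine this with \eqref{N1} and \eqref{Nout}. Choosing first $\theta_0$ small and then $L$ large proves the lemma.
\end{proof}

\subsection{Convergence of the expansion}

\begin{proof}[Proof of Proposition \ref{prop:growth} (ii)]
Let $b_n=[f_n]_1+[\lambda_qf_n]_q$, computed with the weight $\Theta_n$. By \eqref{mode},
\[
|G_2|_\omega\le C\mu^2\lambda^{-1}\Wc,\qquad \|\Wc\|_1+\lambda_q\|\Wc\|_q\le C .
\]
So Lemma \ref{lem:lin} gives $b_2\le C$.

For $n\ge3$ we estimate the terms of \eqref{Sn}, using \eqref{interp} and the boundedness of $\Pb$. If $2\le j\le n-2$, then $\Theta_j\Theta_{n-j}=R\nu^{7/4}\Theta_n$. Hence
\begin{align*}
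R^{d/2}\|E_j\|_2\|E_{n-j}\|_2&\le C\nu^{1/4}\,\Theta_n\,b_jb_{n-j},\\
\lambda_qR^{d/4}\|E_j\|_q\|E_{n-j}\|_q&\le C\nu^{1/(2d)}\,\Theta_n\,b_jb_{n-j}.
\end{align*}
For the other terms, \eqref{mode} gives $\|E_1\|_4\le C\mu R^{1-3d/4}$ and $\|E_1\|_\infty+|\dot p|\le C\mu/\lambda$. Therefore each of
\[
R^{d/2}\|E_1\|_4\|E_{n-1}\|_{4/3},\qquad R^{d/2}|\dot p|\,\|f_{n-1}\|_1,\qquad \lambda_qR^{d/4}\big(\|E_1\|_\infty+|\dot p|\big)\|f_{n-1}\|_d
\]
is at most $C\mu\nu^{-3/4}\Theta_{n-1}b_{n-1}\le C\Theta_nb_{n-1}$. By Lemma \ref{lem:lin},
\[
b_n\le C\Big(b_{n-1}+\sum_{j=2}^{n-2}b_jb_{n-j}\Big).
\]
Comparison with the Catalan recursion gives $b_n\le C^n$.

Choose $\delta$ with $Ce^{LT}\delta\le\frac12$. Since $z\to\infty$, the time $t_\ep$ is well defined and tends to $T$. On $[t_0,t_\ep]$ we have $|\ep|z\le\delta$. So $f=\sum_{n\ge2}\ep^nf_n$ converges there, and
\[
\|f\|_1+\lambda_q\|f\|_q\le CR(\ep\mu)^2 .
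\]

It remains to identify the sum. After undoing the translation, the field $E=\nabla\Phi+\ep E_1+\Pb f$ belongs to $L^\infty([t_0,t_\ep];L^q)$, with norm at most $R(t_\ep)^{-C}$. It solves the equation for $\nabla\Phi_u$, namely
\[
\pa_tE=\Delta E-\Pb\dv\big(E\otimes E-\tfrac12|E|^2I\big).
\]
Since $q>d$, this class is subcritical. The standard contraction argument for Duhamel's formula gives uniqueness in it, smoothness, and a bound for $\|\nabla E(t_\ep)\|_{L^\infty}$ that is polynomial in the norm above. Thus $E=\nabla\Phi_{u_\ep}$, and \eqref{state} follows.
\end{proof}

\section{Control of a confined collapse}\label{sec:rigid}

In this section, constants may depend on $K$ and on bounds for the mass and the second moment at time $t_0$. Note that $\rho\le C$.

\subsection{A priori identities}

Outside $\mathcal B_t$, the function $u$ is bounded in $L^1\cap L^\infty$. The potential of that part of $u$ and its gradient are therefore bounded. In self-similar variables this gives
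\[
|\Phi_{v-\bar v}|+|\nabla\Phi_{v-\bar v}|\le C\bar\nu,\qquad P=\int\bar v\,\Phi_{\bar v}+O(\bar\nu).
\]
It also gives $v\le C\bar\nu$ and $|\nabla\Phi_v|\le C$ on the support of $\nabla\bar\chi$. Integrating the viscous terms by parts, we get, for every smooth function $\psi$ and every $C^1$ field $X$,
\begin{align}
\Big(\int\psi\bar v\Big)'&=\int\bar v\,\mathbf b\cdot\nabla\psi+O(\bar\nu),\label{id1}\\
\int\bar v\,\mathbf b\cdot X&=\int\bar v\,\nabla\Phi_{\bar v}\cdot X+\frac12\int\bar v\,y\cdot X+O(\bar\nu).\label{id2}
\end{align}
In particular $\mathfrak m'=O(\bar\nu)$ and $\mathbf c'=\frac12\mathbf c+O(\bar\nu)$. Since $\mathfrak m\to1$ and $\mathbf c$ is bounded, integration from $\tau=\infty$ gives
\begin{equation}\label{mc}
|\mathfrak m-1|+|\mathbf c|+|\mathbf c'|\le C\bar\nu .
\end{equation}
Finally, $\frac d{dt}\int|x|^2u\le2d\int u$ and $T_*\le K$. So the second moment is bounded, and $\Sc\ge-C$.

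Let $\nabla_T$ be the part of the gradient orthogonal to $y$, and set
\[
\Nc=\int|y|^{d-2}|\nabla_T\Phi_{\bar v}|^2,\qquad X_1=|y|^de_1-d|y|^{d-2}y_1\,y .
\]

\begin{lemma}[Pohozaev identities]\label{lem:poh}
We have
\begin{align}
\int\bar v\,\nabla\Phi_{\bar v}\cdot y&=-\frac{d-2}2\int\bar v\,\Phi_{\bar v},\label{p1}\\
\int\bar v\,\nabla\Phi_{\bar v}\cdot|y|^{d-2}y&=-\frac{\mathfrak m^2}2-(d-2)\Nc,\label{p2}\\
\Big|\int\bar v\,\nabla\Phi_{\bar v}\cdot X_1\Big|&\le C\big(|\mathbf c|+\Nc\big).\label{p3}
\end{align}
\end{lemma}

\begin{proof}
With $E=\nabla\Phi_{\bar v}$ we have $\bar vE=-\dv(E\otimes E-\frac12|E|^2I)$. Thus $\int\bar vE\cdot X$ equals $\int E\cdot H_XE$ plus a boundary term at infinity, where
\[
H_X=\tfrac12\big(\nabla X+\nabla X^{T}\big)-\tfrac12(\dv X)I .
\]
Let $\Pi$ be the projection onto $y^\perp$. For the three fields in the statement, $H_X$ equals
\[
-\tfrac{d-2}2\,I,\qquad -(d-2)|y|^{d-2}\,\Pi,\qquad d(d-2)|y|^{d-2}y_1\,\Pi .
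\]
By the multipole expansion of $\Phi_{\bar v}$, the boundary terms are $0$, $-\mathfrak m^2/2$, and a constant multiple of $\mathfrak m\mathbf c_1$. In the third case, the square of the monopole contributes nothing because it is integrated against $\omega_1$.

Finally, $\int|y|^{d-1}|\nabla_T\Phi_{\bar v}|^2\le C\Nc$. This is clear on a ball containing the support of $\bar v$. Outside that ball it is checked on each harmonic $|y|^{2-d-\ell}Y$ with $\ell\ge1$, where the ratio of the two integrals is $2\ell/(2\ell-1)$ times the radius.
\end{proof}

\subsection{Monotonicity}

Let $\Dc=\int\bar v|\mathbf b|^2$ and $Z=\int\bar v\,\mathbf b\cdot y$. By \eqref{id1}, \eqref{id2} and \eqref{p1},
\begin{equation}\label{Z}
I'=2Z+O(\bar\nu),\qquad Z=\frac I2-\frac{d-2}2P+O(\bar\nu).
\end{equation}
Eliminating $P$ with the definition of $\Hc$, we find
\begin{equation}\label{Z2}
Z=\frac d4(I-1)+(d-2)\big(\Hc-\Hc_0-\bar\nu\Sc\big)+O(\bar\nu).
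\end{equation}

\begin{lemma}\label{lem:mono}
We have $\Hc'\le-\Dc-\frac{d-2}2\bar\nu|\Sc|+C\bar\nu$.
\end{lemma}

\begin{proof}
The quantity $\bar\nu\Sc-P/2$ is the free energy multiplied by $\rho^{d-2}/M_*^2$. By \eqref{free},
\[
\Big(\bar\nu\Sc-\frac P2\Big)'=-\frac{d-2}2\Big(\bar\nu\Sc-\frac P2\Big)-\int v\,\Big|\mathbf b-\frac y2\Big|^2 .
\]
The last integral is at least $\Dc-Z+I/4$. Hence, using the first relation in \eqref{Z},
\[
\Hc'\le-\Dc-\frac{d-2}2\bar\nu\Sc+\Big(\frac{d-2}4P+\frac Z2-\frac I4\Big)+C\bar\nu .
\]
The bracket is $O(\bar\nu)$ by \eqref{Z}. We conclude with $\Sc\ge|\Sc|-C$.
\end{proof}

\subsection{The modulation equation}

\begin{lemma}\label{lem:mod}
We have
\begin{equation}\label{betaeq}
\Big|\beta'-\frac{d-1}2\beta\Big|\le C\Big(\Vc+\Dc+\bar\nu|\Sc|+\bar\nu+(\Hc_0-\Hc)_+\Big).
\end{equation}
\end{lemma}

\begin{proof}
On the support of $\bar v$,
\begin{equation}\label{taylor}
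|y|^d=1+\tfrac d2(|y|^2-1)+O\big((|y|^2-1)^2\big).
\end{equation}
The fields $|y|^{d-2}y$ and $y$ agree on the unit sphere. So by Cauchy-Schwarz, $\int\bar v\,\mathbf b\cdot|y|^{d-2}y=Z+O(\Vc+\Dc)$. Combining this with \eqref{id2}, \eqref{p2}, \eqref{mc} and \eqref{taylor}, we get
\[
Z=\frac d4(I-1)-(d-2)\Nc+O(\Vc+\Dc+\bar\nu).
\]
Comparison with \eqref{Z2} gives
\begin{equation}\label{Nbd}
\Nc=\Hc_0-\Hc+\bar\nu\Sc+O(\Vc+\Dc+\bar\nu).
\end{equation}

Now let $\psi=y_1-\frac d2y_1(|y|^2-1)$. Then $\int\psi\bar v=\mathbf c_1-\frac d2\beta$, and $\nabla\psi=X_1$ on the unit sphere. Also $y\cdot X_1=(1-d)|y|^dy_1$. Hence \eqref{id1}, \eqref{id2}, \eqref{p3}, \eqref{mc} and \eqref{taylor} give
\[
-\frac d2\beta'=\int\bar v\,\mathbf b\cdot X_1+O(\Vc+\Dc+\bar\nu)=-\frac{d(d-1)}4\beta+O(\Nc+\Vc+\Dc+\bar\nu).
\]
We conclude by \eqref{Nbd}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid} and conclusion of the main theorem}\label{sec:end}

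\begin{proof}[Proof of Proposition \ref{prop:rigid} (i)]
The first bound is in \eqref{mc}. By Lemma \ref{lem:mono}, $\Hc+C\bar\nu$ is nonincreasing for some $C$. Suppose that it is smaller than $\Hc_0$ at some time. Then \eqref{Z}, \eqref{Z2}, the bound $\Sc\ge-C$ and $\limsup I\le1$ give $\limsup I'<0$. This is impossible, since $I\ge0$. So $\Hc\ge\Hc_0-C\bar\nu$.

Fix a time $\tau_1$, and let $\eta$ be the value of $(\Hc-\Hc_0)_++\Vc+\bar\nu$ at $\tau_1$. By Lemma \ref{lem:mono},
\[
\int_{\tau_1}^\infty\big(\Dc+\bar\nu|\Sc|\big)\,d\tau\le C\eta .
\]
By \eqref{id1}, $\Vc'\le C\sqrt{\Vc\Dc}+C\bar\nu\le\frac12\Vc+C\Dc+C\bar\nu$. Hence $\Vc(\tau)\le C\eta\,e^{(\tau-\tau_1)/2}$.

The function $\beta$ is bounded and $\frac{d-1}2\ge1$. So we may integrate \eqref{betaeq} from infinity, which gives
\[
|\beta(\tau_1)|\le C\int_{\tau_1}^\infty e^{-(\tau-\tau_1)}\big(\Vc+\Dc+\bar\nu|\Sc|+\bar\nu\big)\,d\tau\le C\eta .\qedhere
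\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rigid} (ii)]
By \eqref{round}, the mass of $\bar v$ in any ball of radius $s$ is at most $Cs^{d-1}$, for large $\tau$. So the kernel $|y-y'|^{2-d}$ is uniformly integrable against $\bar v\otimes\bar v$. In particular $P$ is bounded, $\Hc$ is bounded below, and $\int^\infty\Dc\,d\tau<\infty$.

Let $v_\infty$ be a weak limit of $\bar v(\tau_j)$, where $\tau_j\to\infty$. By \eqref{mc} and \eqref{round}, it is a probability measure with center of mass $0$. It is carried by a sphere $\{y_0+r_0\omega\}$, and its density $\mathfrak s(\omega)$ is bounded above and below.

By \eqref{id1}, $\bar v(\tau_j+s)$ has the same limit for all $s\in[0,1]$. We integrate \eqref{id2} over $[\tau_j,\tau_j+1]$, symmetrize, and pass to the limit. This gives
\[
\int y\cdot X\,dv_\infty=\iint\frac{(X(y)-X(y'))\cdot(y-y')}{|y-y'|^d}\,dv_\infty\,dv_\infty .
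\]
Take $X=g(y)(y-y_0)$, with $g$ arbitrary. On the sphere we have $(y-y_0)\cdot(y-y')=\frac12|y-y'|^2$. Hence
\[
(d-2)\Phi_{v_\infty}=y\cdot(y-y_0)=r_0^2+r_0\,y_0\cdot\omega\qquad\text{a.e. on the sphere}.
\]
On the other hand, $\Phi_{v_\infty}=r_0^{2-d}\sum_\ell\mathfrak s_\ell/(2\ell+d-2)$ there, where $\mathfrak s_\ell$ are the spherical harmonic components of $\mathfrak s$. It follows that $r_0=1$ and $\mathfrak s=1+\frac d{d-2}\,y_0\cdot\omega$. The center of mass is then $\frac{d-1}{d-2}y_0$, so $y_0=0$. Thus $I\to1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo1alias}]
\def\dummy{}\makeatletter\protected@edef\@currentlabel{\ref{thm}}\makeatother\label{theo1alias}
Take $\varphi$ from Proposition \ref{prop:growth}. By Proposition \ref{prop:rigid} (ii), it suffices to exclude that, for small $\ep$, the solution $u_\ep$ is a $K$-confined collapse with $\limsup I\le1$. Suppose that it is, so that \eqref{rigid} holds. We evaluate every quantity at the time $t_\ep$, and $o(\cdot)$ now refers to $\ep\to0$. Recall that $|a|=\delta\nu^{7/8}$. Thus $a^2\ll\nu\ll|a|$.

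\textbf{Step 1}. \emph{The scales are comparable.} By \eqref{state}, every ball of radius $R/10$ centered on the sphere $\{|x-x_\ep|=R\}$ contains a mass at least $c>0$. Such a ball must therefore meet $\mathcal B_{t_\ep}$. In the variable $y$, this sphere has center $y_c=(x_\ep-x_*)/\rho$ and radius $r_c=R/\rho$, and it lies in $\{|y|\le2K'\}$.

Next, $\int\nabla\Phi\cdot E_1=0$ by parity, and $|\int\nabla\Phi\cdot f|\le Ca^2/\nu\le C$. Using \eqref{Ubd} we get
\begin{equation}\label{Plow}
\int|\nabla\Phi_{u_\ep}|^2\ge\int_0^\infty m^2r^{1-d}dr-C\ge\frac{M_R^2}{(d-2)\nu}-C .
\end{equation}
By \eqref{state} we also have $\Sc\le C|\log\nu|$. Hence $\Hc\le-c\,r_c^{2-d}$. As $\Hc\ge-C$ by \eqref{rigid}, we obtain $r_c\ge c$. Thus $\rho\approx R$ and $\bar\nu\approx\nu$.

\textbf{Step 2}. \emph{Moments.} For smooth $\psi$, the relations \eqref{state}, \eqref{Ubd} and \eqref{mode} give
\begin{equation}\label{test}
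M_*\int\psi\bar v=\int_{\Sb}\psi(y_c+r_c\omega)\,(M_R+a\omega_1)\,d\omega+O(\nu)+o(|a|).
\end{equation}
The error $o(|a|)$ comes only from $\ep w_1$. We take $\psi=1$ and $\psi=y$, and use \eqref{rigid} and $M_R\to1$. This gives $M_*\to1$ and
\begin{equation}\label{yc}
y_c=-\frac{r_ca}d\,e_1+o(|a|).
\end{equation}
If $\psi$ is radial in $y$, then $\psi\bar\chi$ differs by $O(|y_c|)$ from a function that is radial about $x_\ep$. So the total contribution of $\ep w_1$ is $O(a^2)$, and
\[
M_*\int\psi\bar v=M_R\,\psi(r_c)+O(\nu).
\]
Consequently,
\[
M_*=M_R+O(\nu),\qquad I=r_c^2+O(\nu),\qquad \Vc=(r_c^2-1)^2+O(\nu).
\]

\textbf{Step 3}. \emph{Contradiction.} By \eqref{Plow} and Step 2,
\[
\Hc\le-\frac{r_c^{2-d}}{2(d-2)}-\frac{r_c^2}4+C\nu|\log\nu|\le\Hc_0-c(r_c-1)^2+C\nu|\log\nu| .
\]
With the lower bound in \eqref{rigid}, this yields $(r_c-1)^2\le C\nu|\log\nu|$. Hence $(\Hc-\Hc_0)_++\Vc\le C\nu|\log\nu|$. The last bound in \eqref{rigid} now gives
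\[
|\beta|\le C\nu|\log\nu| .
\]
On the other hand, apply \eqref{test} with $\psi=y_1(|y|^2-1)$. Since $r_c\to1$, \eqref{yc} gives
\[
\beta=\frac2d\,y_c\cdot e_1+o(|a|)=-\frac{2a}{d^2}+o(|a|).
\]
Therefore $\delta\nu^{7/8}\le C\nu|\log\nu|$. This is false for small $\ep$, because $\nu(t_\ep)\to0$.
\end{proof}

\appendix

\section{Functional analysis}\label{app}

The operator $\Pb$ is bounded for $\|\cdot\|_p$ when $1<p<\infty$. Indeed, it commutes with $\mathcal C$, and Riesz transforms are bounded on $L^p(r^{d-1}dr;L^2(\Sb))$; see \cite{Co,CL}.

Let $\mathcal I$ be an integral operator that commutes with rotations, and let $k(x,y)$ be the norm of its kernel. Schur's test on the sphere gives
\[
|\mathcal IF|_\omega(|x|)\le\int k(x,y)\,|F|_\omega(|y|)\,dy .
\]
So bounds for such kernels transfer to the norms $\|\cdot\|_p$. This applies to the usual $L^p\to L^q$ estimates for the heat kernel and its gradient. Moreover, the average of the heat kernel over any sphere, seen from a point at distance $r$ from its center, is at most $Ct^{-1/2}r^{1-d}$. Therefore
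\begin{equation}\label{heat}
\|\mathbf 1_{\{r\ge R/4\}}e^{t\Delta}F\|_q\le C\big(t^{-1/2}R^{1-d}\big)^{1-1/q}\,\|F\|_1 .
\end{equation}

If $\dot\Theta\ge c\,\Theta/\sigma>0$ and $0\le\theta<1$, then
\begin{equation}\label{conv}
\int_{t_0}^t(t-s)^{-\theta}\sigma(s)^{\theta-1}\Theta(s)\,ds\le C\Theta(t).
\end{equation}
To see this, note that $|\dot\sigma|\le C$. Where $t-s$ is small compared with $\sigma(t)$, we have $\sigma(s)\approx\sigma(t)$ and $\Theta(s)\le\Theta(t)$. Elsewhere $t-s\ge c\,\sigma(s)$, and the integrand is at most $C\dot\Theta(s)$.

\begin{lemma}[Smoothing]\label{lem:smooth}
The propagator $\mathcal P_{t,s}$ of $\Fc$ satisfies
\[
\|\mathcal P_{t,s}\dv S\|_1\le C\big((t-s)^{-1/2}+R(s)^{-d/2}\big)\|S\|_1 .
\]
\end{lemma}

\begin{proof}
The propagator is a contraction for $\|\cdot\|_1$. So we may assume that $t-s\le cR(s)^d$, and then $R$ varies by a bounded factor on $[s,t]$.

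Let $\mathcal D^*=\pa_s+\Delta+\nabla\Phi\cdot\nabla$, and let $\mathcal D^*\psi=0$ with $|\psi(t)|\le1$. We have the one-sided bound $\nabla^2\Phi\le B\le CR^{-d}$. Hence
\[
\mathcal D^*|\nabla\psi|^2\ge-CR^{-d}|\nabla\psi|^2,\qquad \mathcal D^*\psi^2=2|\nabla\psi|^2 .
\]
The maximum principle for $(t-s)|\nabla\psi|^2+C'\psi^2$ gives $|\nabla\psi(s)|\le C(t-s)^{-1/2}$. By duality, the kernel $k(x,y)$ of $\mathcal P_{t,s}$ satisfies
\[
\sup_y\int|\nabla_yk(x,y)|\,dx\le C(t-s)^{-1/2}.
\]
This bound transfers to $\|\cdot\|_1$ as explained above.
\end{proof}

\begin{lemma}[Dense range]\label{lem:dense}
Let $t_0<t_1<T$, let $g\in C_c^\infty(\Rb^d)$ be of the form $g_1(|x|)x_1$, and let $\eta>0$. There is $\varphi\in C_c^\infty(\Rb^d)$ of the same form such that the solution of $\pa_tw=\mathcal Lw$, $w(t_0)=\varphi$, satisfies $\sup\jx^{d+1}|w(t_1)-g|\le\eta$.
\end{lemma}

\begin{proof}
On $[t_0,t_1]$, the operator $\jx^{d+1}\mathcal L\jx^{-d-1}$ is the sum of $\Delta$, of a first order operator with smooth bounded coefficients, and of a bounded operator on $L^2$. Solutions of the adjoint equation therefore satisfy $\|(\pa_t+\Delta)\psi\|_{L^2}\le C\|\psi\|_{H^1}$.

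By the backward uniqueness theorem of Lions and Malgrange \cite{LM}, such a solution vanishes identically if it vanishes at $t_0$. Hence, for any $t'\in(t_0,t_1)$, the image of $C_c^\infty$ at time $t'$ is dense in $H=L^2(\jx^{2d+2}dx)$.

Choose $t'$ so close to $t_1$ that the solution equal to $g$ at time $t'$ is within $\eta/2$ of $g$ at time $t_1$, in the weighted supremum norm. By parabolic regularity, the flow from $t'$ to $t_1$ is bounded from $H$ to that norm. So it suffices to approximate $g$ in $H$ at time $t'$. Finally, we replace $\varphi$ by its component along $\omega_1$. This projection commutes with $\mathcal L$ and is bounded for the norms above.
\end{proof}

\end{document}
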